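\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\bT}{\mathbf T}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\osc}{osc}
\title[Soliton resolution for nonlinearly damped NLS]{Soliton resolution and sharp adiabatic decay for a nonlinearly damped Schr\"odinger equation on the line}
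\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the focusing cubic Schr\"odinger equation on the line with a damping term $i\varepsilon|u|^qu$, $q>2$. For generic localized data of arbitrary size and for small $\varepsilon$, we prove that the solution is at all times a sum of finitely many solitons and a remainder of size $t^{-1/2}$ in $L^\infty$, uniformly in $\varepsilon$. The amplitudes of the solitons obey the adiabatic law predicted by soliton perturbation theory. If at least one soliton is present, the $L^\infty$ norm therefore decays exactly like $t^{-1/q}$, with a coefficient independent of the datum. The total mass absorbed equals the initial mass of the solitons up to $O(\sqrt\varepsilon)$, and the remaining mass undergoes modified scattering. The condition $q>2$ is sharp.
\end{abstract}
\maketitle

\section{Introduction}

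The focusing cubic Schr\"odinger equation
\begin{equation}\label{eq:cubic}
 i\partial_tu+\partial_x^2u+2|u|^2u=0,\qquad x\in\R,
\end{equation}
describes pulses in optical fibers and in elongated Bose--Einstein condensates. Its generic localized solutions break up into dispersive radiation and solitons
$a\sech(a(x-2kt-x_0))e^{i(kx+(a^2-k^2)t+\gamma)}$ \cite{ZS,BJM}. Multi-photon absorption and three-body recombination lead to the non-integrable equation
\begin{equation}\label{eq:nls}
 i\partial_tu+\partial_x^2u+2|u|^2u+i\varepsilon|u|^qu=0,\qquad u(0)=u_0\in\Sigma,
\end{equation}
where $\varepsilon>0$ and $\Sigma=\{u\in H^1(\R):xu\in L^2(\R)\}$. Three-body losses correspond to $q=4$.

The mass of a solution of \eqref{eq:nls} satisfies
\begin{equation}\label{eq:mass}
 \frac d{dt}\norm u_2^2=-2\varepsilon\norm u_{q+2}^{q+2}.
\end{equation}
A soliton of amplitude $a$ has mass $2a$. If it kept its shape while losing mass, \eqref{eq:mass} would give the adiabatic law
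\begin{equation}\label{eq:adiabatic}
 \dot a=-c_q\varepsilon a^{q+1},\qquad a(t)=\bigl(a(0)^{-q}+qc_q\varepsilon t\bigr)^{-1/q},
 \qquad c_q:=\int_\R\sech^{q+2}x\,dx.
\end{equation}
This is the prediction of formal soliton perturbation theory \cite{KM,KN,KiMa}.

Shakarov \cite{Sh} recently proved an adiabatic law for all times on the torus, near spatially homogeneous solutions, with an error that is small relative to the decaying amplitude. We ask whether the same holds for solitons on the line, and whether it describes general large solutions. Energy estimates cannot decide this. The mass of each soliton tends to zero, whereas the mass of the radiation does not. Measured in $L^2$, the radiation thus becomes infinitely large compared with the solitons, even if it is initially very small.

To state the result, we recall the Zakharov--Shabat system
\begin{equation}\label{eq:zs}
 \partial_x\psi=\begin{pmatrix}z/2&-u\\ \bar u&-z/2\end{pmatrix}\psi,\qquad \Re z\ge0.
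\end{equation}
Let $\psi^-$ be the solution asymptotic to $(e^{zx/2},0)$ at $-\infty$, and set
$\mathfrak a(z;u)=\lim_{x\to+\infty}e^{-zx/2}\psi^-_1(x)$. The zeros of $\mathfrak a$ in $\Re z>0$ are the \emph{eigenvalues} of $u$. The soliton above has the single eigenvalue $a+ik$. We call $u\in\Sigma$ \emph{generic} if $\mathfrak a$ has no zero on $\Re z=0$ and its zeros are simple, with distinct imaginary parts. This is the usual genericity condition of inverse scattering \cite{BC,BJM}. It defines an open set, on which the number of eigenvalues is finite and locally constant, and it places no restriction on the size of $u$.

\begin{theorem}\label{thm:main}
Let $q>2$, and let $u_*\in\Sigma$ be generic, with $N\ge0$ eigenvalues. There are $\varepsilon_*,\eta_*,C>0$, depending only on $q$ and $u_*$, with the following property. Assume
\[
 0<\varepsilon\le\varepsilon_*,\qquad \norm{u_0-u_*}_\Sigma\le\eta_*.
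\]
Denote the eigenvalues of $u_0$ by $a_j^0+ik_j^0$, $1\le j\le N$, and put
\begin{equation}\label{eq:Aj}
 A_j(t)=\bigl((a_j^0)^{-q}+qc_q\varepsilon t\bigr)^{-1/q}.
\end{equation}
Then there are real numbers $k_j^+$ and real continuous functions $X_j,\gamma_j$ such that the global solution of \eqref{eq:nls} satisfies, for all $t\ge0$,
\begin{equation}\label{eq:resolution}
 \Bigl\|u(t)-\sum_{j=1}^NA_j(t)\sech\bigl(A_j(t)(x-X_j(t))\bigr)e^{i(k_j^+x+\gamma_j(t))}\Bigr\|_\infty\le\frac C{(1+t)^{1/2}},
\end{equation}
\begin{equation}\label{eq:paths}
 |k_j^+-k_j^0|\le C\sqrt\varepsilon,\qquad |X_j(t)-2k_j^+t|\le C(1+t)^{1/2}.
\end{equation}
Moreover, there is $\alpha\in L^2\cap L^\infty$ such that
\begin{equation}\label{eq:scattering}
 \lim_{t\to\infty}\Bigl\|u(t)-t^{-1/2}\alpha\bigl(\tfrac x{2t}\bigr)
 \exp\Bigl(\tfrac{ix^2}{4t}+2i\bigl|\alpha\bigl(\tfrac x{2t}\bigr)\bigr|^2\log t\Bigr)\Bigr\|_2=0.
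\end{equation}
\end{theorem}

Since $q>2$, the error in \eqref{eq:resolution} is smaller than each $A_j(t)$ by a factor $O(t^{1/q-1/2})$. Every soliton therefore survives forever and recovers its exact shape relative to its amplitude. The solitons determine the solution in $L^\infty$, while the radiation determines it in $L^2$. Taking $u_*=\sech x$ gives the relative asymptotic stability of a single decaying soliton.

The theorem also identifies the decay rate and the total loss of mass.

\begin{corollary}\label{cor:decay}
In the setting of Theorem~\ref{thm:main}, $\norm{u(t)}_\infty=O(t^{-1/2})$ if $N=0$, and
\begin{equation}\label{eq:sup}
 \lim_{t\to\infty}(qc_q\varepsilon t)^{1/q}\norm{u(t)}_\infty=1\qquad\text{if }N\ge1.
\end{equation}
In both cases,
\begin{equation}\label{eq:loss}
 \Bigl|\,\norm{u_0}_2^2-\lim_{t\to\infty}\norm{u(t)}_2^2-2\sum_{j=1}^Na_j^0\,\Bigr|\le C\sqrt\varepsilon.
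\end{equation}
\end{corollary}

For three-body losses, \eqref{eq:sup} reads $\norm{u(t)}_\infty\sim(\frac{64}{15}\varepsilon t)^{-1/4}$. By \eqref{eq:loss}, in the limit of vanishing damping all the mass of the solitons is absorbed, and none of the mass of the radiation.

For $q\le2$, a soliton cannot decay adiabatically.

\begin{proposition}\label{prop:sharp}
Let $0<q\le2$ and $\varepsilon>0$. No solution $u\in C([0,\infty);H^1)$ of \eqref{eq:nls} satisfies
\[
 \bigl\|u(t)-A(t)\sech\bigl(A(t)(x-X(t))\bigr)e^{i(kx+\gamma(t))}\bigr\|_\infty=o(A(t))\qquad(t\to\infty)
\]
with $k\in\R$, real functions $X,\gamma$, and $t^{1/q}A(t)\to c\in(0,\infty)$.
\end{proposition}

\begin{remark}
Suppose that $\norm{u_0}_2^2>2\sum a_j^0$, that is, $u_0$ is not a pure multi-soliton. Then $\alpha\ne0$ for small $\varepsilon$, by \eqref{eq:loss}, and \eqref{eq:scattering} shows that the rate in \eqref{eq:resolution} is optimal. We do not determine the asymptotics of the phases $\gamma_j$, and we do not treat solitons with equal velocities.
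\end{remark}

\subsection{Damping of arbitrary strength}
If $u$ solves \eqref{eq:nls} with coefficient $\varepsilon\lambda^{q-2}$, then $\lambda u(\lambda^2t,\lambda x)$ solves it with coefficient $\varepsilon$. For any fixed $\varepsilon>0$, the theorem thus covers the data $\lambda u_0(\lambda x)$ with $\lambda$ small. In particular, for every $\varepsilon>0$ and every $N$, an open set of data produces exactly $N$ solitons which persist for all time.

\subsection{Relation to previous work}
The Cauchy problem with nonlinear damping was studied in \cite{ASp,ACS}. Decay results in the whole space, such as \cite{CHN,KMS}, concern dispersive regimes or upper bounds. Adiabatic behavior for all times was established on the torus, for cnoidal waves under linear damping by Antonelli and Shakarov \cite{ASh}, and near constants under nonlinear damping in \cite{Sh}. The latter work is our starting point, and we follow it in measuring errors relative to the decaying amplitude. As noted there, the modulation theory of Weinstein \cite{We} can be expected to reach only times of order $1/\varepsilon$. To our knowledge, \eqref{eq:adiabatic} had not been justified for all times even for one soliton.

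For the integrable equation \eqref{eq:cubic}, soliton resolution in $\Sigma$ is due to Borghese, Jenkins and McLaughlin \cite{BJM}, and we use it as an input. Asymptotic stability of solitons was proved by inverse scattering in \cite{CP,Sa}, and by perturbative methods in \cite{LL,Li}; see \cite{CG} for other conservative nonlinearities. These stability theorems concern small radiation and solitons whose amplitudes have positive limits. The closest large-data result for a perturbed equation is that of Deift and Zhou \cite{DZ}, revisited in \cite{CLT}. It treats small conservative perturbations of the defocusing equation, which has no solitons. Theorem~\ref{thm:main} is a focusing and dissipative counterpart, with any number of solitons, in the whole range $q>2$.

Several of our tools come from earlier work. The B\"acklund transform was used to reduce the stability of solitons to that of soliton-free solutions in \cite{DP,MP,CP,KT}. The evolution of an eigenvalue under a perturbation is the basis of \cite{KM,KN}. Our control of the radiation combines the Galilean vector field, as in Hayashi and Naumkin \cite{HN}, with averaging on the scale $\sqrt t$, as in Ifrim and Tataru \cite{IT}. The slow growth of the linearized flow around the exact solution $ct^{-1/2}e^{ix^2/4t+2i|c|^2\log t}$ goes back to Banica and Vega \cite{BV}. The Fourier weight in our corrected energy is modeled on the ghost weight of Alinhac \cite{Al}.

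\subsection{Notation and idea of the proof}
We write $\norm\cdot_p$ for the norm of $L^p(\R)$, and $D=-i\partial$. The symbol $\lesssim$ denotes inequality up to a constant independent of time and of $\varepsilon$. Except in the proof of Proposition~\ref{prop:sharp}, we assume $q>2$ and $\varepsilon\le1$. The functions
\begin{equation}\label{eq:scales}
 m(t)=(1+\varepsilon t)^{-1/q},\qquad \delta(t)=\frac1{m(t)\sqrt t}
\end{equation}
measure the amplitude of the solitons and the relative amplitude of the radiation. For $t\ge1$,
\begin{equation}\label{eq:deltabound}
 \varepsilon m^q\le t^{-1}=m^2\delta^2,\qquad \delta\le2t^{-5\vartheta},\qquad \vartheta:=\frac{q-2}{10q}\in\Bigl(0,\frac1{10}\Bigr).
\end{equation}

At each time we remove the $N$ solitons by B\"acklund transforms. The resulting function $v$ solves \eqref{eq:cubic} with a forcing term, which we split into three parts. The first is localized at the solitons and oscillates in time, and a normal form removes it. The second is linear in $v$ and is not localized. It reflects the slow change of the phase shift that a soliton imposes on the radiation. Its size is $|v|/t$, with no small factor, but it is skew-adjoint. The third part is controlled by local smoothing along the paths of the solitons.

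It remains to show that $\norm{(x+2it\partial_x)v}_2$ grows more slowly than $t^{1/4}$. If $\sqrt t\,|v|\le K$, the usual energy estimate gives only $t^{CK^2}$. We construct a corrected energy which replaces the exponent $CK^2$ by $1/8$, for every $K$.

Section~\ref{sec:prelim} collects known facts and two linear estimates. Section~\ref{sec:removal} computes the forcing term. Section~\ref{sec:stability} contains the corrected energy and the bootstrap argument, and Section~\ref{sec:rest} completes the proofs.

\section{Preliminary estimates}\label{sec:prelim}

\begin{lemma}\label{lem:global}
For $u_0\in\Sigma$ and $0\le\varepsilon\le1$, equation \eqref{eq:nls} has a unique solution in $C([0,\infty);\Sigma)$. It depends continuously on $(u_0,\varepsilon)$ on bounded time intervals, and
$\norm{u(t)}_{H^1}\lesssim1$, $\norm{xu(t)}_2\lesssim1+t$.
\end{lemma}
\begin{proof}
The nonlinearities are locally Lipschitz on $\Sigma$, so only the bounds need a proof. For $E=\norm{u_x}_2^2-\norm u_4^4$ we have
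\[
 \dot E\le4\varepsilon\norm u_{q+4}^{q+4}\le-2\norm u_\infty^2\frac d{dt}\norm u_2^2.
\]
The mass is nonincreasing, so the Gagliardo--Nirenberg inequality gives $\norm u_\infty^2\lesssim\norm u_{H^1}^2\lesssim E+C$. Gronwall's lemma then bounds $E$. Finally, $\frac d{dt}\norm{xu}_2^2\le4\norm{xu}_2\norm{u_x}_2$.
\end{proof}

\subsection{The undamped equation}
A number $z=a+ik$ with $a>0$ is an eigenvalue of $u\in\Sigma$ exactly when \eqref{eq:zs} has a nonzero solution $\psi\in L^2$. It is simple exactly when $\int\psi_1\psi_2\ne0$. In that case the B\"acklund transform of $u$ is
\[
 v=u-S_a(w),\qquad w=\frac{\psi_1}{\psi_2}\in\C\cup\{\infty\},\qquad S_a(w):=\frac{2aw}{1+|w|^2}.
\]
By \eqref{eq:zs},
\begin{equation}\label{eq:riccati}
 w_x=zw-u-\bar uw^2=-\bar zw-v-\bar vw^2.
\end{equation}
These relations are invariant under the reflection
\begin{equation}\label{eq:reflection}
 (x,z,w)\longmapsto(-x,\bar z,1/\bar w).
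\end{equation}
We use the following classical facts; see \cite{DP,KT}.
\begin{itemize}
\item[(B1)] One has $\mathfrak a(\zeta;v)=\frac{\zeta+\bar z}{\zeta-z}\mathfrak a(\zeta;u)$. The normal matrix $\zeta+\bar z-2a\psi\psi^*/|\psi|^2$, whose eigenvalues are $\zeta-z$ and $\zeta+\bar z$, maps solutions of \eqref{eq:zs} for $(\zeta,u)$ to solutions for $(\zeta,v)$.
\item[(B2)] The flow of \eqref{eq:cubic} preserves $\mathfrak a$ and commutes with $u\mapsto v$.
\item[(B3)] The eigenvalue $z$ and the function $v\in\Sigma$ depend smoothly on $u\in\Sigma$. So does $w\in\Sigma(I)$, for any closed right half-line $I$ on which $w$ is finite. The derivative of $z$ in the direction $f$ is
\begin{equation}\label{eq:dz}
 \int(f\psi_2^2+\bar f\psi_1^2)\,dx\Big/\int\psi_1\psi_2\,dx.
\end{equation}
\end{itemize}
The weight in (B3) causes no difficulty: near $+\infty$, $w$ is the small fixed point in $\Sigma$ of $w=\int_x^\infty e^{z(x-x')}(u+\bar uw^2)\,dx'$, and \eqref{eq:reflection} takes care of $-\infty$.

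We also use the long-time asymptotics of a solution $u$ of \eqref{eq:cubic} with generic datum in $\Sigma$, from the main theorem of \cite{BJM}.
\begin{itemize}
\item[(A1)] If $a+ik$ is an eigenvalue, then $|u(t,2kt+x)|\to a\sech(a(x-x_0))$ as $t\to\infty$, for some $x_0$ and every $x$. If no eigenvalue has imaginary part $k$, the limit is zero.
\item[(A2)] If there are no eigenvalues, there is $\alpha\in C_0(\R)$ with $|\alpha|^2\in H^1$ such that, uniformly in $x\in\R$,
\[
 \sqrt t\,u(t,x)=\alpha(\tfrac x{2t})\exp\bigl(\tfrac{ix^2}{4t}+2i|\alpha(\tfrac x{2t})|^2\log t\bigr)+O(t^{-1/4}).
\]
\end{itemize}
The expansion in \cite{BJM} is stated in space-time cones, in order to select the solitons. Without eigenvalues, $x/t$ enters the Riemann--Hilbert analysis only through a translation of the reflection coefficient, and the error is bounded in terms of the $H^1$ norm of that coefficient. It is therefore uniform in $x$, as in \cite{DM}; see also \cite[Section~3]{CP}.

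\subsection{Two linear estimates}
For a large parameter $s$ and an interval $I$, or a finite union of intervals, set
\[
 \cD=\partial_x-\frac{ix}{2s},\qquad \norm h_{Y(I)}=\norm h_{L^\infty(I)}+\norm{\cD h}_{L^2(I)}.
\]
We write $Y=Y(\R)$, and $O_Y(\delta)$ for a function with norm $O(\delta)$ on the set under consideration. Multiplication by $e^{-ix^2/4s}$ turns $\cD$ into $\partial_x$. Hence every $C^2$ map $\Phi:\C^n\to\C$ which commutes with phase rotations acts as a Lipschitz map on bounded subsets of $Y(I)^n$, uniformly in $s$ and $I$.

\begin{lemma}\label{lem:ode}
Let $C_0^{-1}\le|\Re\zeta|\le C_0$ and $\norm V_{L^1(I)}+\norm V_{L^\infty(I)}+\norm{V_x}_{L^2(I)}\le C_0$. Let $h$ be a bounded solution of $h_x=(\zeta+V)h+F$ on an interval $I$. Assume one of the following:
\begin{itemize}
\item[(a)] $I=\R$;
\item[(b)] $\Re\zeta>0$ and $I$ is a right half-line;
\item[(c)] $\Re\zeta<0$ and $h$ vanishes at a point within distance $C_0$ of the left end of $I$.
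\end{itemize}
Then, for $s$ large and with constants depending only on $C_0$,
\[
 \norm h_{Y(I)}+s^{-1/2}\norm h_{L^2(I)}\lesssim\norm F_{Y(I)}.
\]
\end{lemma}
\begin{proof}
In each case Duhamel's formula has a kernel bounded by $Ce^{-c|x-x'|}$, so $\norm h_\infty\lesssim\norm F_\infty$. Let a tilde denote multiplication by $e^{-ix^2/4s}$, and put $b=\zeta-ix/2s$. Then $\norm{1/b}_\infty\lesssim1$, $\norm{1/b}_2\lesssim s^{1/2}$, and
\begin{equation}\label{eq:htilde}
 \tilde h=(\tilde h_x-V\tilde h-\tilde F)/b.
\end{equation}
Differentiating the equation for $\tilde h$ and using \eqref{eq:htilde}, we get
\[
 \tilde h_{xx}=\Bigl(b+V-\frac i{2sb}\Bigr)\tilde h_x+V_x\tilde h+\tilde F_x+\frac i{2sb}(V\tilde h+\tilde F).
\]
The last three terms have $L^2$ norm $\lesssim\norm F_{Y(I)}$. The function $\tilde h_x$ grows at most linearly, and in case (c) it equals $\tilde F$ at the zero of $h$. Duhamel's formula and Young's inequality give $\|\tilde h_x\|_2\lesssim\norm F_{Y(I)}$. The $L^2$ bound for $h$ follows from \eqref{eq:htilde}.
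\end{proof}

In particular, $R_\zeta=(\partial_x-\zeta)^{-1}$ is bounded on $Y$. Since $[\cD,R_\zeta]=-\frac i{2s}R_\zeta^2$,
\begin{equation}\label{eq:commres}
 \norm{[\cD,R_\zeta]h}_2\lesssim s^{-1/2}\norm h_Y.
\end{equation}
There is also a local version. If $I'$ is obtained from $I$ by removing a length $L\ge1$ at each finite end, then
\begin{equation}\label{eq:local}
 \norm h_{Y(I')}\lesssim\norm{(\partial_x-\zeta)h}_{Y(I)}+e^{-cL}\norm h_{Y(I)}.
\end{equation}
Indeed, extend $F=(\partial_x-\zeta)h$ to $\R$ by continuing $\tilde F$ by constants. On $I$, the function $h-R_\zeta F$ is a multiple of $e^{\zeta x}$. It vanishes if $I$ is unbounded in the direction in which $|e^{\zeta x}|$ grows. Otherwise we translate by $L$ in that direction and use $|b(x)|\lesssim L|b(x\pm L)|$.

The second estimate is a form of local smoothing. It involves the skew-adjoint operator $\Gamma=\frac y2\partial_y+\frac14$.

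\begin{lemma}\label{lem:smoothing}
Let $\delta$ be small and $\ell=\log^2\delta$. For $0\le\tau\le1$, let $R(\tau)$ be supported within distance $O(\delta\ell)$ of a point $y_0(\tau)$, and assume
\[
 |y_0'-y_0/2|\lesssim\delta^{-1/2},\qquad \norm{R(\tau)}_2\lesssim\delta^{-1/2},\qquad \Bigl|\int R(\tau)\,dy\Bigr|\lesssim(\delta\ell)^{1/2}.
\]
Then the solution of $H_\tau+\Gamma H=iH_{yy}+R$, $H(0)=0$, satisfies $\norm{H(\tau)}_2\lesssim\delta^{1/5}$ on $[0,1]$.
\end{lemma}
\begin{proof}
By duality it suffices to bound $\int_0^1|\int R\bar U\,dy|\,d\tau$, where $U$ solves the homogeneous equation and $\norm U_2=1$. We have $U(\tau,y)=e^{-\tau/4}U_0(1-e^{-\tau},e^{-\tau/2}y)$, with $U_0$ a free Schr\"odinger wave. In the variables of $U_0$, each path $y_0+r$ with $|r|\le1$ becomes a curve $c(t)$ of speed $O(\delta^{-1/2})$. Split $U=U_{\rm lo}+U_{\rm hi}$ by cutting $U_0$ smoothly at frequency $\lambda_0=C\delta^{-1/2}$, with $C$ large.

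Bernstein's inequality gives $|U_{\rm lo}|\lesssim\delta^{-1/4}$ and $|\partial_yU_{\rm lo}|\lesssim\delta^{-3/4}$. Since $\norm R_1\lesssim\ell^{1/2}$,
\[
 \Bigl|\int R\bar U_{\rm lo}\,dy\Bigr|\lesssim(\delta\ell)^{1/2}\delta^{-1/4}+\ell^{1/2}\,\delta\ell\,\delta^{-3/4}\lesssim\ell^{3/2}\delta^{1/4}.
\]
For dyadic $\lambda\ge\lambda_0$, let $P_\lambda$ be the Littlewood--Paley projection, and consider $f\mapsto(P_\lambda e^{it\partial^2}f)(c(t))$. By nonstationary phase, its $TT^*$ kernel is $O(\lambda(1+\lambda^2|t-t'|)^{-2})$. Its norm from $L^2$ to $L^2_t$ is thus $O(\lambda^{-1/2})$. Summing over $\lambda$ and integrating in $r$, we find that $U_{\rm hi}$ has $L^2_{\tau,y}$ norm $O((\delta\ell/\lambda_0)^{1/2})$ on the support of $R$. It contributes $O(\ell^{1/2}\delta^{1/4})$.
\end{proof}

\section{Removal of the solitons}\label{sec:removal}
In this section time is frozen, and units are chosen so that the solitons have amplitude of order one. Let $\delta$ be small, $s=\delta^{-2}$ and $\ell=\log^2\delta$.

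Suppose that $u\in\Sigma$ has distinct simple eigenvalues $z_j=a_j+ik_j$, $1\le j\le N$, and possibly others. We remove them one at a time:
\begin{equation}\label{eq:chain}
 v_N=u,\qquad v_{n-1}=v_n-S_{a_n}(w_n),\qquad v=v_0,
\end{equation}
where $w_n$ is associated with the eigenvalue $z_n$ of $v_n$. A ring, as in $\mathring z_n$ or $\mathring v$, denotes the derivative with respect to $u$ in the direction $-|u|^qu$. We assume, for fixed constants $C_1,K$ and some points $\widehat X_j$, that
\begin{gather}
 C_1^{-1}\le a_j\le C_1,\qquad |k_i-k_j|\ge C_1^{-1}\quad(i\ne j),\label{eq:H1}\\
 |v_j-v_{j-1}|(\widehat X_j)\ge a_j/2,\qquad |\widehat X_j/2s-k_j|\le\delta^{1/2},\label{eq:H2}\\
 \norm v_Y\le(K+1)\delta.\label{eq:H3}
\end{gather}
The $k_j$ are not assumed to be bounded.

A \emph{profile} is a smooth function $G(z,r)$, defined for $z=(z_1,\dots,z_N)$ satisfying \eqref{eq:H1} and $r\in\R$, with the following property. After any number of applications of $\partial_r$, $\partial_{a_j}$, $\partial_{k_j}$ and $\sum_jk_j\partial_{k_j}$, it is $O(e^{-c|r|})$ for some $c>0$, uniformly in $z$. Given $X_j=\widehat X_j+O(1)$ and $\theta_j\in\R$, we write
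\[
 [G]_j(x)=e^{i\theta_j+ik_j(x-X_j)}G(z,x-X_j),\qquad p_j(x)=e^{i\theta_j-\bar z_j(x-X_j)}.
\]
By \eqref{eq:H1} and \eqref{eq:H2}, $|[G]_j|+|\cD[G]_j|\lesssim e^{-c|x-X_j|}$. The points $X_j$ are ordered like the $k_j$, at mutual distances $\gtrsim s$. Thus $\norm{[G]_j}_Y\lesssim1$, and nonlinear interactions between terms with different centers are $O_Y(e^{-cs})$.

Fix a smooth real function $\sigma$ equal to $\pm1$ for $\pm r\ge1$, and put $\sigma_j=\sigma(x-X_j)$. Define
\begin{equation}\label{eq:T}
 \cT=\frac i2\sum_{j=1}^N\bigl(\sigma_j\mu_j(D)+\mu_j(D)\sigma_j\bigr),\qquad
 \mu_j(\xi)=\frac{2c_qa_j^{q+1}(\xi-k_j)}{a_j^2+(\xi-k_j)^2}.
\end{equation}
Each $\mu_j(D)$ is a combination of the resolvents $R_{ik_j\pm a_j}$. So $\cT$ is bounded on $Y$, and it is bounded and skew-adjoint on $L^2$. We call a function $\rho$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
 \norm\rho_Y\lesssim\delta,\qquad\norm\rho_{Y(\mathcal O)}\lesssim\delta^2,\qquad
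 \mathcal O:=\{x:|x-X_j|\ge\ell\text{ for all }j\}.
\end{equation}

\begin{proposition}\label{prop:removal}
There are profiles $G_1,\dots,G_N$, independent of $u$ and $\delta$, such that the following holds for small $\delta$. Under \eqref{eq:H1}--\eqref{eq:H3}, there are $X_j=\widehat X_j+O(1)$ and $\theta_j$ with these properties.
\begin{itemize}
\item[(i)] $u=\sum_j[a_j\sech(a_jr)]_j+O_Y(\delta)$ and $\norm{u-v}_2\lesssim1$. Moreover, $|v_j-v_{j-1}|\ge3a_j/4$ at a point within distance $O(1)$ of $X_j$.
\item[(ii)] The eigenfunction $\psi$ of $u$ at $z_j$ satisfies $|\int\psi_1\psi_2|\gtrsim\norm\psi_2^2$, and $\mathring z_j=-c_qa_j^{q+1}+O(\delta)$.
\item[(iii)] $\mathring v=\sum_j[G_j]_j+\cT v+\rho$, with $\rho$ admissible.
\end{itemize}
They remain true if $(X_j,\theta_j)$ is changed so that $p_j$ is multiplied by $1+O(\delta)$. All constants depend only on $q,N,C_1,K$.
\end{proposition}

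\begin{proof}
\emph{Step 1: reconstruction of $u$.} We begin with an explicit computation. For $j<n$ put
\[
 \kappa=\kappa_{nj}=\frac{\bar z_n+z_j}{\bar z_n-\bar z_j},\qquad
 \lambda=\lambda_{nj}=\frac{z_n+\bar z_j}{\bar z_j-\bar z_n}.
\]
These are smooth functions of $a_n$, $a_j$ and $(k_n-k_j)^{-1}$. We have $|\lambda|=|\kappa|$, and $\kappa$ stays in a compact subset of $\C\setminus(-\infty,0]$. If $p$ is a multiple of $e^{-\bar z_jx}$ and $Q=S_{a_j}(p)$, then
\begin{equation}\label{eq:explicit}
 w=\frac{(1-\kappa)p}{1+\kappa|p|^2}\quad\text{satisfies}\quad
 w_x=-\bar z_nw-Q-\bar Qw^2,\qquad Q+S_{a_n}(w)=S_{a_j}(\lambda p).
\end{equation}
Both identities follow by substitution. For the first, use $1-\kappa=2a_j/(\bar z_j-\bar z_n)$. For the second, use
\[
 |1+\kappa|p|^2|^2+|1-\kappa|^2|p|^2=(1+|p|^2)(1+|\kappa p|^2)
\]
and $a_j+a_n(1-\kappa)=\bar\kappa(a_j\kappa+a_n(1-\kappa))=a_j\lambda$.

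By \eqref{eq:H2}, $\frac14\le|w_n(\widehat X_n)|\le4$. Let $p_{nn}$ be the multiple of $e^{-\bar z_nx}$ which equals $w_n$ at $\widehat X_n$. For $j<n$, set $p_{nj}=\lambda_{nj}^{\pm1}p_{n-1,j}$, with the sign of $k_j-k_n$. We define $X_j$ and $\theta_j$ by $p_j=p_{Nj}$. Then $|X_j-\widehat X_j|\le L-1$ for a fixed $L$. We claim that
\begin{equation}\label{eq:vn}
 v_n=Q_n+O_Y(\delta),\qquad Q_n:=\sum_{j\le n}S_{a_j}(p_{nj}),
\end{equation}
and that on $I_n=[\widehat X_n-L,\infty)$,
\begin{equation}\label{eq:wn}
 w_n=w_n^0+O_Y(\delta),\qquad
 w_n^0:=p_{nn}+\sum_{j<n,\ k_j>k_n}\frac{(1-\kappa_{nj})p_{n-1,j}}{1+\kappa_{nj}|p_{n-1,j}|^2}.
\end{equation}
Each term of these sums has the form $[G]_j$ for a profile $G$. For $p_{nn}$ this is meant on $I_n$, after a cutoff to the left of $I_n$.

For $n=0$, \eqref{eq:vn} is \eqref{eq:H3}. Assume it for $n-1$, and put $f=v_{n-1}-Q_{n-1}$ and $h=w_n-w_n^0$. By \eqref{eq:riccati} and \eqref{eq:explicit}, on $I_n$ we have
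\[
 h_x=(-\bar z_n-2\bar Q_{n-1}w_n^0)h-\bar Q_{n-1}h^2-f-\bar f(w_n^0+h)^2+O_Y(e^{-cs}).
\]
Also $h(\widehat X_n)=O(e^{-cs})$. After subtracting $O(e^{-cs})p_{nn}$ from $h$, we may assume that this value is zero. Consider a compact subinterval of $I_n$ which contains $\widehat X_n$ and on which $\norm h_Y\le1$. There Lemma~\ref{lem:ode}(c) gives $\norm h_Y\lesssim\delta+\norm h_Y^2$. Enlarging the interval continuously, we find that $w_n$ is finite on $I_n$ and that \eqref{eq:wn} holds. The lemma also gives $\norm{w_n}_{L^2(I_n)}\lesssim1+s^{1/2}\delta\lesssim1$.

Now \eqref{eq:chain} and \eqref{eq:explicit} yield \eqref{eq:vn} on $I_n$. The half-line $(-\infty,\widehat X_n+L]$ is handled by \eqref{eq:reflection}, which preserves the $Y$ norm and produces the factor $\lambda^{-1}$. This proves the claim and (i). The remaining steps use $X_j,\theta_j$ only through \eqref{eq:vn}, \eqref{eq:wn} and their reflections. These are unaffected when $p_j$ is multiplied by $1+O(\delta)$.

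\emph{Step 2: the eigenvalues.} The eigenfunction of $v_j$ at $z_j$ satisfies $\psi_1=w_j\psi_2$ and $\partial_x\psi_2=(\bar v_jw_j-z_j/2)\psi_2$. On $I_j$, the function $\bar v_jw_j$ is the sum of a term bounded in $L^1$ and a term $O(\delta)$. Together with \eqref{eq:reflection}, this gives
\[
 |\psi(x)|\lesssim e^{-c|x-X_j|}|\psi(X_j)|.
\]
The matrices in (B1) have condition numbers $|z_j+\bar z_n|/|z_j-z_n|\lesssim1$. Hence the same bound holds for the eigenfunction $\psi$ of $u$, which we normalize by $|\psi(X_j)|=1$.

By (i), $\psi$ solves \eqref{eq:zs} for the potential $S_{a_j}(p_j)$ up to an error $O(\delta)$ in $L^2$. A translation and a diagonal unitary gauge reduce this system to the case $z=a_j$, $u=a_j\sech(a_jr)$. The resulting operator is Fredholm from $H^1$ to $L^2$, and its kernel is spanned by
\[
 \psi^0=\sech(a_jr)\bigl(e^{-a_jr/2},e^{a_jr/2}\bigr).
\]
In this gauge, therefore, $\psi=c\psi^0+O_{H^1}(\delta)$ with $|c|$ comparable to $1$. We have $\int\psi_1^0\psi_2^0=2/a_j$ and $(\psi^0_1)^2+(\psi^0_2)^2=2\sech(a_jr)$. Inserting this in \eqref{eq:dz} proves (ii).

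\emph{Step 3: the leading part of $\mathring v$.} We show by descending induction that there are profiles $G_{nj}$ with
\begin{equation}\label{eq:gn}
 \mathring v_n=\sum_{j=1}^N[G_{nj}]_j+O_Y(\delta).
\end{equation}
For $n=N$ this follows from (i), since $\mathring v_N=-|u|^qu$. Differentiating \eqref{eq:riccati} and \eqref{eq:chain} gives, on $I_n$,
\begin{align}
 \partial_x\mathring w_n&=(z_n-2\bar v_nw_n)\mathring w_n+\mathring z_nw_n-\mathring v_n-\overline{\mathring v_n}\,w_n^2,\label{eq:ringw}\\
 \mathring v_{n-1}&=\mathring v_n-\frac{2\mathring a_nw_n}{1+|w_n|^2}
 -2a_n\frac{\mathring w_n-w_n^2\overline{\mathring w_n}}{(1+|w_n|^2)^2}.\label{eq:ringv}
\end{align}
Up to interactions of size $e^{-cs}$, we have $-2\bar Q_nw_n^0=\sum_jV_j(z,x-X_j)$ on $I_n$. By (ii), \eqref{eq:wn} and \eqref{eq:gn}, the last three terms of \eqref{eq:ringw} equal $\sum_j[F_j]_j+O_Y(\delta)$. Here $V_j,F_j$ are profiles, and the sums run over $k_j\ge k_n$. Set
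\[
 \Psi_j(z,r)=-\int_0^\infty\exp\Bigl(-(z_n-ik_j)r'-\int_r^{r+r'}V_j\Bigr)F_j(z,r+r')\,dr'.
\]
This is again a profile. Indeed, $\sum_ik_i\partial_{k_i}$ acts on $e^{-i(k_n-k_j)r'}$ as $r'\partial_{r'}$, which can be integrated by parts, and the other derivatives pass under the integral.

Since $\partial_r\Psi_j=(z_n-ik_j+V_j)\Psi_j+F_j$, the difference $h=\mathring w_n-\sum_j[\Psi_j]_j$ solves
\[
 h_x=(z_n-2\bar Q_nw_n^0)h+O_Y\bigl(\delta+\delta\norm h_{Y(I_n)}\bigr).
\]
Its norm is finite by (B3), so Lemma~\ref{lem:ode}(b) gives $h=O_Y(\delta)$. Then \eqref{eq:ringv} gives an expansion of $\mathring v_{n-1}$ of the form \eqref{eq:gn} on $I_n$. Reflection gives one on $(-\infty,\widehat X_n+L]$. We glue the two profiles centered at $X_n$ with the partition of unity $\frac12(1\pm\sigma_n)$. This proves \eqref{eq:gn}.

Set $G_j=G_{0j}$, and define $\rho$ by the identity in (iii). Then $\norm\rho_Y\lesssim\delta$.

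\emph{Step 4: away from the solitons.} Let $J$ be a component of $\{x:|x-X_j|\ge\ell/2\text{ for all }j\}$. On $J$, each $\sigma_n$ equals a constant $\varsigma_n=\pm1$. If $\varsigma_n=-1$, we replace $w_n$ by $1/\bar w_n$. Profiles are $O_Y(e^{-c\ell})=O_Y(\delta^2)$ on $J$. By Steps 1 and 3, all of $v_n,w_n,\mathring v_n,\mathring w_n$ are therefore $O_Y(\delta)$ there.

Write $\equiv$ for equality up to $O_Y(\delta^2)$ on $J$, and set $D_n=\varsigma_n(\partial_x-ik_n)$ and $d_n=-c_qa_n^{q+1}$. Dropping the higher-order terms in \eqref{eq:riccati}, \eqref{eq:chain}, \eqref{eq:ringw} and \eqref{eq:ringv}, we obtain $\mathring v_N\equiv0$ and
\begin{align*}
 (D_n+a_n)w_n&\equiv-v_{n-1},& v_n&\equiv v_{n-1}+2a_nw_n,\\
 (D_n-a_n)\mathring w_n&\equiv d_nw_n-\mathring v_n,& \mathring v_{n-1}&\equiv\mathring v_n-2d_nw_n-2a_n\mathring w_n.
\end{align*}
By \eqref{eq:local}, we can solve these relations successively with the resolvents on $\R$, shortening $J$ each time by a small multiple of $\ell$. Introduce the commuting Fourier multipliers
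\[
 B_n=\frac{D_n-a_n}{D_n+a_n},\qquad M_n=\frac{2d_nD_n}{D_n^2-a_n^2}=i\varsigma_n\mu_n(D).
\]
The first line gives $v_n\equiv B_n\cdots B_1v$ and $w_n\equiv-(D_n+a_n)^{-1}B_{n-1}\cdots B_1v$. The second line is then the recursion $\mathring v_{n-1}\equiv B_n^{-1}\mathring v_n+M_nv_{n-1}$, so
\[
 \mathring v_n\equiv(M_{n+1}+\dots+M_N)B_n\cdots B_1v.
\]
In particular $\mathring v\equiv\sum_nM_nv$. Since $(\sigma_n-\varsigma_n)v$ vanishes on $J$, \eqref{eq:local} also gives $\cT v\equiv\sum_nM_nv$. Hence $\norm\rho_{Y(\mathcal O)}\lesssim\delta^2$, which proves (iii).
\end{proof}

\section{Corrected energy and relative stability}\label{sec:stability}
We describe the radiation in self-similar variables. For a function $v(t,x)$, put
\[
 W[v](\tau,y)=\sqrt t\,e^{-ix^2/4t}v(t,x),\qquad \tau=\log t,\qquad y=x/\sqrt t.
\]
Then $\norm{(x+2it\partial_x)v}_2=2t^{1/4}\norm{\partial_yW[v]}_2$. We shall meet equations of the form
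\begin{equation}\label{eq:W}
 W_\tau+\tfrac y2W_y=iW_{yy}+2i|W|^2W+\bT W+F,
\end{equation}
where $\bT(\tau)$ is bounded and skew-adjoint on $L^2$. Equation \eqref{eq:cubic} corresponds to $\bT=0$ and $F=0$.

Suppose that $W$ is continuous in $\tau$ with values in $H^1$ and solves \eqref{eq:W}. Let $\Omega(\tau,y)$ be a real function, and assume $|W|+|\Omega|\le K_1$. Fix $\varrho\in C_c^\infty(\R)$ with $\varrho\ge0$ and $\int\varrho=1$. Set $\osc W=\sup_{|y-y'|\le1}|W(y)-W(y')|$ and
\[
 \omega(\tau)=\osc W+\norm{\Omega_y}_\infty+\norm{\bT-i\Omega}_{H^1\to L^2}+\norm{\varrho*(F+\bT W-i\Omega W)}_\infty.
\]
The average $V=\varrho*W$ satisfies
\begin{equation}\label{eq:V}
 |W-V|+|V_y|+|V_{yy}|+\bigl|V_\tau+\tfrac y2V_y-i(2|V|^2+\Omega)V\bigr|\le C(K_1)\,\omega.
\end{equation}
For the last term, convolve \eqref{eq:W} with $\varrho$ and use $\varrho*(yW_y)-yV_y=-(y\varrho)'*W$.

\begin{lemma}\label{lem:energy}
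For every $K_1\ge1$ there are $\eta,C>0$ with the following property. If $|W|+|\Omega|\le K_1$ and $\omega\le\eta$ on $[\tau_0,\tau_1]$, then every solution $H\in C([\tau_0,\tau_1];L^2)$ of
\begin{equation}\label{eq:H}
 H_\tau+\Gamma H+\tfrac14H=iH_{yy}+4i|W|^2H+2iW^2\bar H+\bT H+R
\end{equation}
satisfies
\[
 \norm{H(\tau)}_2\le Ce^{-(\tau-\tau_0)/8}\norm{H(\tau_0)}_2+C\int_{\tau_0}^\tau e^{-(\tau-\tau')/8}\norm{R(\tau')}_2\,d\tau'.
\]
\end{lemma}
\begin{proof}
Write $Z=\bar VH=Z_1+iZ_2$ with $Z_1,Z_2$ real, and put $\Xi=2|V|^2+\Omega$ and $\bT'=\bT-i\Omega$. By \eqref{eq:V},
\begin{equation}\label{eq:H2form}
 H_\tau+\Gamma H+\tfrac14H=iH_{yy}+i\Xi H+4iVZ_1+\bT'H+R',
\end{equation}
where $\norm{R'}_2\lesssim\norm R_2+\eta\norm H_2$. Since $\bT'$ is skew-adjoint, duality gives $\norm{\bT'H}_{H^{-1}}\le\eta\norm H_2$. We multiply \eqref{eq:H2form} by $\bar V$, use \eqref{eq:V} and take real parts. The terms with $\Xi$ cancel, and $4i|V|^2Z_1$ is imaginary. Thus
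\begin{equation}\label{eq:Z}
 \partial_\tau Z_1+\Gamma Z_1+\tfrac14Z_1=-\partial_y^2Z_2+O_{H^{-2}}\bigl(\norm R_2+\eta\norm H_2\bigr).
\end{equation}

Let $M=(128K_1)^2$, and let $P$ be a large number to be fixed below. Define the even symbols
\[
 \varphi=\Bigl(\frac{\xi^2+1}{\xi^2+2}\Bigr)^P,\quad d=\frac{\xi^2}{(\xi^2+1)(\xi^2+2)},\quad
 \chi=\frac1{1+\xi^2},\quad n=M\chi^2-\frac4{\xi^2+8K_1^2}.
\]
They satisfy
\begin{equation}\label{eq:symbols}
 \tfrac12\xi\varphi'=P\varphi d,\qquad n\ge M\chi^2-\frac1{2K_1^2},\qquad
 |\xi n'|+|8+2\xi^2n-8\chi^2|\le C_2d,
\end{equation}
with $C_2$ depending only on $K_1$. The last bound holds because both functions are $O(\xi^2)$ at zero and $O(\xi^{-2})$ at infinity. With the notation $\norm h_\beta^2=\int\beta|\hat h|^2d\xi$, the \emph{corrected energy} is
\begin{equation}\label{eq:corrected}
 \cE=\norm H_\varphi^2+\int\varphi n|\hat Z_1|^2\,d\xi.
\end{equation}

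Below, $o(1)$ denotes a quantity that tends to zero with $\eta$, for fixed $K_1$ and $P$. Each of the symbols $\beta=\varphi,\sqrt\varphi,\sqrt{\varphi d}$ is a constant plus an $H^1$ function. The latter has a convolution kernel $k_\beta\in L^1$. Hence
\[
 \norm{[\beta(D),\bar V]}_{L^2\to L^2}+\norm{[\beta(D),\Xi]}_{L^2\to L^2}\lesssim\int|k_\beta(r)|\min(1,\eta|r|)\,dr=o(1).
\]
It follows that
\begin{equation}\label{eq:garding}
 \norm{Z_1}_\beta^2+\norm{Z_2}_\beta^2\le K_1^2\norm H_\beta^2+o(1)\norm H_2^2\qquad\text{for }\beta=\varphi,\ \varphi d.
\end{equation}
Since $\varphi\ge2^{-P}$, \eqref{eq:symbols} and \eqref{eq:garding} show for small $\eta$ that
\begin{equation}\label{eq:coercive}
 \tfrac14\norm H_\varphi^2+M\norm{Z_1}_{\varphi\chi^2}^2\le\cE\lesssim\norm H_2^2.
\end{equation}
So $\cE$ is comparable to $\norm H_2^2$.

We differentiate \eqref{eq:corrected} using \eqref{eq:H2form} and \eqref{eq:Z}. This is legitimate because $\varphi n=O(\xi^{-2})$. The operator $\Gamma$ contributes $-\frac12\int\xi\beta'|\hat h|^2$ to the derivative of $\int\beta|\hat h|^2$. The term $i\Xi H$ contributes only a commutator. The term $\bT'H$ contributes $2\Re\langle\bT'H,(\varphi(D)-1)H\rangle=o(1)\cE$, because $\varphi-1=O(\xi^{-2})$. The term $4iVZ_1$ contributes
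\[
 8\int Z_1\,\Im\bigl(\bar V\varphi(D)H\bigr)\,dy=8\int Z_1\,\varphi(D)Z_2\,dy+o(1)\cE.
\]
Altogether,
\begin{align*}
 \cE_\tau+\tfrac12\cE={}&-P\Bigl(\norm H_{\varphi d}^2+\int\varphi dn|\hat Z_1|^2\Bigr)-\frac12\int\varphi\,\xi n'|\hat Z_1|^2\\
 &+\Re\int\varphi\,(8+2\xi^2n)\hat Z_1\overline{\hat Z_2}+o(1)\cE+O\bigl(\cE^{1/2}\norm R_2\bigr).
\end{align*}
By \eqref{eq:symbols} and \eqref{eq:garding}, the right-hand side is at most
\[
 \Bigl(-\frac P2+C_2K_1^2\Bigr)\norm H_{\varphi d}^2+8\norm{Z_1}_{\varphi\chi^2}\norm{Z_2}_\varphi+o(1)\cE+C\cE^{1/2}\norm R_2.
\]
Choose $P=2C_2K_1^2$. By \eqref{eq:garding} and \eqref{eq:coercive}, the second term is at most $(16K_1M^{-1/2}+o(1))\cE=(\frac18+o(1))\cE$. For small $\eta$ we obtain $\cE_\tau\le-\frac14\cE+C\cE^{1/2}\norm R_2$, and the lemma follows.
\end{proof}

If $W$ solves \eqref{eq:W}, then $H=W_y$ solves \eqref{eq:H} with
\begin{equation}\label{eq:R}
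 R=F_y+[\partial_y,\bT]W.
\end{equation}

\subsection{The starting time}
We first apply the lemma without damping. Let $v_n^*$ be obtained by \eqref{eq:chain} from the solution of \eqref{eq:cubic} with datum $u_*$. By (B1) and (B2), $v_n^*$ is a generic solution of \eqref{eq:cubic} whose eigenvalues are the first $n$ eigenvalues of $u_*$. Put $W^*=W[v_0^*]$.

By (A2), $K_0=\sup_{\tau\ge0}\norm{W^*}_\infty$ is finite. Moreover $\osc W^*\to0$, since $\alpha$ is uniformly continuous and $|\alpha|^2$ is H\"older continuous. Lemma~\ref{lem:energy}, with $\bT$, $\Omega$, $F$ and $R$ equal to zero, gives $\|W^*_y(\tau)\|_2\to0$. By (A1), $|v_j^*-v_{j-1}^*|$ tends to the amplitude of the $j$-th soliton along the path of that soliton.

Now let $\eta_2>0$ be given. We can choose $T$ arbitrarily large, and then $\varepsilon_*,\eta_*$ small, so that the following holds, by Lemma~\ref{lem:global} and (B3). The eigenvalues of $u_0$ continue to simple eigenvalues $z_j(t)=a_j(t)+ik_j(t)$ of $u(t)$ on $[0,T]$, and at $t=T$,
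\begin{equation}\label{eq:start}
 \norm{W[v]}_\infty\le K_0+1,\quad\norm{\partial_yW[v]}_2\le\eta_2,\quad
 \max_{|x-2k_jT|\le\sqrt T}|v_j-v_{j-1}|\ge\tfrac34a_j.
\end{equation}

As long as the $z_j$ remain simple and distinct, we have
\begin{equation}\label{eq:veq}
 \dot z_j=\varepsilon\mathring z_j,\qquad v_t=iv_{xx}+2i|v|^2v+\varepsilon\mathring v.
\end{equation}
To see this, let $\Phi_h$ be the flow of \eqref{eq:cubic}. Duhamel's formula gives $u(t+h)=\Phi_hu(t)-h\varepsilon|u|^qu+o(h)$ in $\Sigma$. By (B2) and (B3), $v(t+h)=\Phi_hv(t)+h\varepsilon\mathring v+o(h)$, and likewise for $z_j$. Thus $z_j$ and $e^{-it\partial_x^2}v$ have continuous right derivatives, which proves \eqref{eq:veq}. In particular $|z_j(T)-z_j(0)|\le C_T\varepsilon$.

\subsection{Keeping the radiation relatively small}
Put $K=K_0+3$, and let $\eta_1\in(0,1]$. We work on a time interval beginning at $T$ on which the $z_j$ are simple and
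\begin{gather}
 \tfrac12\le a_j/A_j\le2,\qquad|k_i-k_j|\ge\tfrac12|k_i^0-k_j^0|,\label{eq:b1}\\
 \max_{|x-2k_jt|\le2\sqrt{t/\delta}}|v_j-v_{j-1}|\ge\tfrac12a_j,\label{eq:b2}\\
 \norm{W[v]}_\infty\le K,\qquad\norm{\partial_yW[v]}_2\le\eta_1.\label{eq:b3}
\end{gather}
Here $\delta=\delta(t)$ is given by \eqref{eq:scales}. We shall choose $\eta_1$, then $\eta_2$, then $T$, and finally $\varepsilon_*$ and $\eta_*$. In this subsection the implicit constants do not depend on these choices.

The rescaling $u\mapsto m^{-1}u(\cdot/m)$, $z\mapsto z/m$ commutes with \eqref{eq:chain}. It turns \eqref{eq:b1}--\eqref{eq:b3} into \eqref{eq:H1}--\eqref{eq:H3}, with $s=m^2t=\delta^{-2}$ and with $C_1$ depending only on $q$ and $u_*$. By \eqref{eq:deltabound}, Proposition~\ref{prop:removal} applies if $T$ is large. In the original variables, it gives
\begin{gather}
 \Bigl\|u-\sum_ja_j\sech(a_j(x-X_j))e^{i\theta_j+ik_j(x-X_j)}\Bigr\|_\infty\lesssim t^{-1/2},\qquad\norm{u-v}_2\lesssim m^{1/2},\label{eq:decomp}\\
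 \bigl|\dot z_j+c_q\varepsilon a_j^{q+1}\bigr|\lesssim\varepsilon m^qt^{-1/2}.\label{eq:zdot}
\end{gather}

\emph{Step 1: modulation.} We omit the index $j$, and set
\[
 U(t,r)=m^{-1}e^{-i\theta-ikr/m}u(t,X+r/m),\qquad Q(r)=\tfrac am\sech\bigl(\tfrac amr\bigr).
\]
Then $U=Q+O(\delta)$ on compact sets. Fix a nonzero even $\phi\in C_c^\infty(\R)$ which is nonincreasing in $|r|$, so that $\int Q\phi\gtrsim1$ and $\int Q'\phi'\gtrsim1$. By the implicit function theorem, after multiplying $p_j$ by $1+O(\delta)$ we may assume
\begin{equation}\label{eq:orth}
 \Im\int U\phi\,dr=0,\qquad\Re\int U\phi'\,dr=0.
\end{equation}
This choice is locally unique. Since $u\in C_tH^1\cap C^1_tH^{-1}$, the functions $X$ and $\theta$ are $C^1$.

Let $\Lambda_1=\dot\theta-k\dot X+k^2-a^2$ and $\Lambda_2=m(\dot X-2k)$. We have $|\dot m|+|\dot z|\lesssim\varepsilon m^{q+1}$. Hence \eqref{eq:nls} gives, in the sense of distributions on compact sets,
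\[
 U_t=-i\Lambda_1U+\Lambda_2U_r+im^2\bigl(U_{rr}+2|U|^2U-(a/m)^2U\bigr)+O(\varepsilon m^q).
\]
The bracket vanishes for $U=Q$. Differentiating \eqref{eq:orth} and using \eqref{eq:deltabound}, we get
\begin{equation}\label{eq:modulation}
 |\Lambda_1|+|\Lambda_2|\lesssim m^2\delta.
\end{equation}
In particular $|\dot X_j-2k_j|\lesssim t^{-1/2}$. Also $|\dot k_j|\lesssim t^{-3/2}$, by \eqref{eq:zdot}. Together with \eqref{eq:start}, this yields
\begin{equation}\label{eq:X}
 |X_j-2k_jt|\lesssim\sqrt t.
\end{equation}
Next, \eqref{eq:zdot} gives $\frac d{dt}a_j^{-q}=qc_q\varepsilon(1+O(\delta))$. Since $\int_T^t\delta\le2t\delta(t)$, we conclude that
\begin{equation}\label{eq:ak}
 |a_j/A_j-1|\le C_T\varepsilon m^q+C\delta,\qquad
 |k_j-k_j^0|\le C_T\varepsilon+C\int_0^\infty\frac{\varepsilon\,dt}{(1+\varepsilon t)\sqrt t}\le C_T\varepsilon+C\sqrt\varepsilon.
\end{equation}

\emph{Step 2: a normal form.} Let $P_j=-i(a_j^2-\partial_r^2)^{-1}G_j$, with $G_j$ from Proposition~\ref{prop:removal}. These are profiles. Define
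\[
 v^c=\varepsilon m^{q-1}\sum_je^{i\theta_j+ik_j(x-X_j)}P_j\bigl(z/m,m(x-X_j)\bigr).
\]
Apply $\partial_t-i\partial_x^2$ to the $j$-th term. Apart from the factor $\varepsilon m^{q-1}e^{i\theta_j+ik_j(x-X_j)}$, the result is
\[
 m^2G_j+i\Lambda_1P_j-\Lambda_2\partial_rP_j,
\]
plus profiles multiplied by $\dot m/m$, $\dot a_i/m$ or $\dot k_i/m$. This is where the vector field $\sum k_i\partial_{k_i}$ is needed, since $\frac d{dt}(k_i/m)=\dot k_i/m-(\dot m/m)(k_i/m)$. By \eqref{eq:modulation} and \eqref{eq:deltabound}, all terms except $m^2G_j$ are profiles multiplied by $O(m^2\delta)$. A term $[G]_j$ multiplied by $O(\delta)$ is admissible.

After rescaling, $v^c$ has $Y$ norm $O(\varepsilon m^{q-2})=O(\delta^2)$. Replacing $v$ by $v-v^c$ in the cubic term of \eqref{eq:veq} and in $\cT v$ therefore produces only admissible errors. Let $\tilde v$ denote the rescaling of $v-v^c$. We have shown that $v-v^c$ solves the second equation in \eqref{eq:veq} with $\varepsilon\mathring v$ replaced by
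\[
 \varepsilon m^{q+1}(\cT\tilde v+\rho)(mx),\qquad\rho\text{ admissible}.
\]

Set $W=W[v-v^c]$ and $\nu=\varepsilon tm^q\le1$. From now until the end of Step 3, $x=y/\delta$ denotes the rescaled space variable, so that $\tilde v=\delta e^{iy^2/4}W$. We have
\begin{equation}\label{eq:Wdiff}
 \norm{W-W[v]}_\infty+\norm{\partial_y(W-W[v])}_2\lesssim\delta^{1/2},
\end{equation}
and $W$ solves \eqref{eq:W} with
\[
 \bT=\nu e^{-iy^2/4}\,\cT\,e^{iy^2/4},\qquad F=\nu\delta^{-1}e^{-iy^2/4}\rho.
\]

\emph{Step 3: bounds for the source terms.} Let $y_j=X_j/\sqrt t$. We call the intervals $\mathcal C_j=\{|y-y_j|<\delta\ell\}$ the cores. Put $\Omega=\nu\sum_j|\mu_j(\delta y/2)|$, so that $|\Omega|\lesssim1$ and $|\Omega_y|\lesssim\delta$. The kernel $\check\mu_j$ of $\mu_j(D)$ is $O(e^{-c|r|})$, and
\[
 \bT h(y)=\frac{i\nu}2\sum_j\int\bigl(\sigma_j(x)+\sigma_j(x-r)\bigr)\check\mu_j(r)e^{-ixr/2s+ir^2/4s}h(y-\delta r)\,dr.
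\]
Replace $h(y-\delta r)$ by $h(y)$, $\sigma_j(x-r)$ by $\sigma_j(x)$, and $e^{ir^2/4s}$ by $1$. What remains is $i\nu\sum_j\sigma_j(x)\mu_j(x/2s)h(y)$. By \eqref{eq:H2}, $\sigma_j(x)$ differs from the sign of $\mu_j(x/2s)$ only where $|\mu_j(x/2s)|\lesssim\delta^{1/2}$. Therefore
\[
 |(\bT-i\Omega)h(y)|\lesssim\int e^{-c|r|}|h(y-\delta r)-h(y)|\,dr+\Bigl(\delta^{1/2}+\sum_je^{-c|y-y_j|/\delta}\Bigr)|h(y)|.
\]
This gives $\norm{\bT-i\Omega}_{H^1\to L^2}\lesssim\delta^{1/2}$. With \eqref{eq:admissible} and \eqref{eq:b3}, it also gives
\begin{equation}\label{eq:Fbound}
 |F+\bT W-i\Omega W|\lesssim1\ \text{ on the cores},\qquad|F+\bT W-i\Omega W|\lesssim\delta^{1/2}\ \text{ elsewhere}.
\end{equation}
Since $\osc W\le\norm{W_y}_2$, we obtain
\begin{equation}\label{eq:omega}
 \omega\lesssim\norm{W_y}_2+\delta^{1/2}.
\end{equation}

The source \eqref{eq:R} is $R=\nu\delta^{-2}e^{-iy^2/4}(\cD\rho+[\cD,\cT]\tilde v)$. In $[\cD,\cT]\tilde v$, the terms containing $\sigma_j'$ are $O(\delta e^{-c|y-y_j|/\delta})$. The others are $O(\delta^2)$ in $L^2_x$, by \eqref{eq:commres}. Thus \eqref{eq:admissible} implies
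\begin{equation}\label{eq:R1}
 \norm R_{L^2_y(\mathcal C_j)}\lesssim\delta^{-1/2},\qquad\norm R_{L^2_y(\R\setminus\bigcup_j\mathcal C_j)}\lesssim\delta^{1/2}.
\end{equation}
On each core, $R$ has a small integral. Indeed,
\[
 R=\partial_y(F+\bT W-i\Omega W)+i\partial_y(\Omega W)-\bT W_y.
\]
We use \eqref{eq:Fbound} at the endpoints of $\mathcal C_j$ for the first term, and the Cauchy--Schwarz inequality for the other two. This gives
\begin{equation}\label{eq:R2}
 \Bigl|\int_{\mathcal C_j}R\,dy\Bigr|\lesssim(\delta\ell)^{1/2}.
\end{equation}

\emph{Step 4: closing the estimates.} Let $\tau_0=\log T$, and let $H^\flat$ solve
\[
 H^\flat_\tau+\Gamma H^\flat+\tfrac14H^\flat=iH^\flat_{yy}+R,\qquad H^\flat(\tau_0)=0.
\]
By Step 1, $\partial_\tau y_j-y_j/2=\sqrt t(\dot X_j-X_j/t)=O(1)$. On a unit interval in $\tau$, the function $\delta$ varies by a bounded factor. There we apply Lemma~\ref{lem:smoothing} to the restriction of $R$ to each core, using \eqref{eq:R1} and \eqref{eq:R2}. The rest of $R$ is bounded directly by \eqref{eq:R1}. Summing over unit intervals and using \eqref{eq:deltabound}, we find
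\[
 \|H^\flat(\tau)\|_2\lesssim\sum_{l\ge0}e^{-l/4}e^{-\vartheta(\tau-l)}\lesssim e^{-\vartheta\tau}.
\]
The function $W_y-H^\flat$ solves \eqref{eq:H} with a source of norm $O(\|H^\flat\|_2)$. By \eqref{eq:b3}, \eqref{eq:Wdiff} and \eqref{eq:omega}, Lemma~\ref{lem:energy} applies if $\eta_1$ is small and $T$ is large. This fixes $\eta_1$. Since $\vartheta<1/8$, the lemma and \eqref{eq:start} give
\begin{equation}\label{eq:Hdecay}
 \norm{W_y(\tau)}_2+\omega(\tau)\lesssim\eta_2e^{-(\tau-\tau_0)/8}+e^{-\vartheta\tau}.
\end{equation}
By \eqref{eq:V}, the derivative of $|V|$ along the curves $y=ce^{\tau/2}$ is $O(\omega)$. Integrating, and using \eqref{eq:Wdiff}, we conclude that
\[
 \norm{W[v]}_\infty\le K_0+1+C(\eta_2+T^{-\vartheta}),\qquad\norm{\partial_yW[v]}_2\le C(\eta_2+T^{-\vartheta}).
\]

For $\eta_2$ small and $T$ large, this strictly improves \eqref{eq:b3}. Estimate \eqref{eq:X} and Proposition~\ref{prop:removal}(i) strictly improve \eqref{eq:b2}. For $\varepsilon_*$ small, \eqref{eq:ak} strictly improves \eqref{eq:b1}. Finally, at a finite endpoint of the time interval the $z_j$ converge, by \eqref{eq:zdot}. Their limits are simple eigenvalues, by the lower bound in Proposition~\ref{prop:removal}(ii). By continuity, \eqref{eq:b1}--\eqref{eq:b3} and all their consequences hold for every $t\ge T$.

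\section{End of the proofs of Theorem \ref{thm:main}, Corollary \ref{cor:decay} and Proposition \ref{prop:sharp}}\label{sec:rest}
The time $T$ is now fixed, and constants may depend on it.

\subsection{The solitons and the mass}
By \eqref{eq:zdot}, $k_j(t)$ converges to a limit $k_j^+$, with $|k_j-k_j^+|\lesssim t^{-1/2}$. Then \eqref{eq:paths} follows from \eqref{eq:X} and \eqref{eq:ak}. By \eqref{eq:ak} and \eqref{eq:deltabound}, $|a_j-A_j|\lesssim m\delta=t^{-1/2}$.

The derivatives of $a\sech(ar)e^{ikr}$ with respect to $a$ and $k$ are bounded by an absolute constant. We may therefore replace $(a_j,k_j)$ by $(A_j,k_j^+)$ in \eqref{eq:decomp}. With $\gamma_j=\theta_j-k_j^+X_j$, this proves \eqref{eq:resolution} for $t\ge T$. On $[0,T]$ we extend $X_j$ and $\gamma_j$ by constants and increase $C$.

We have $(qc_q\varepsilon t)^{1/q}A_j\to1$ and $t^{-1/2}=o(A_j)$. Moreover $A_j|X_i-X_j|\to\infty$ for $i\ne j$. Hence \eqref{eq:resolution} implies \eqref{eq:sup}.

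The remainder in \eqref{eq:decomp} is $O(t^{-1/2})$ in $L^\infty$ and bounded in $L^2$. For $t\ge T$, it follows that
\[
 \norm u_{q+2}^{q+2}=c_q\sum_ja_j^{q+1}+O\bigl(m^qt^{-1/2}+t^{-q/2}\bigr).
\]
By \eqref{eq:mass} and \eqref{eq:zdot},
\[
 \Bigl|\frac d{dt}\Bigl(\norm u_2^2-2\sum_ja_j\Bigr)\Bigr|\lesssim\frac\varepsilon{(1+\varepsilon t)\sqrt t}+\varepsilon t^{-q/2}.
\]
The right-hand side has integral $O(\sqrt\varepsilon)$ over $[T,\infty)$, and the interval $[0,T]$ contributes $O(\varepsilon)$. Since $a_j\to0$, this proves \eqref{eq:loss} and Corollary~\ref{cor:decay}.

\subsection{Convergence of the radiation}
Let $\mathcal V(\tau,\xi)=V(\tau,2\xi e^{\tau/2})$. By \eqref{eq:V} and \eqref{eq:Hdecay},
\[
 \partial_\tau\mathcal V=i\bigl(2|\mathcal V|^2+\Omega(\tau,2\xi e^{\tau/2})\bigr)\mathcal V+O(e^{-\vartheta\tau}).
\]
Thus $|\mathcal V|$ converges at an exponential rate. For $\xi\notin\{k_1^+,\dots,k_N^+\}$, the bound $\Omega(\tau,2\xi e^{\tau/2})\lesssim\sum_jm/|\xi-k_j|$ shows that the term $\Omega$ is integrable in $\tau$. Hence there is a bounded measurable $\alpha$ such that $e^{-2i|\alpha(\xi)|^2\tau}\mathcal V(\tau,\xi)\to\alpha(\xi)$ for all such $\xi$.

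We have $\norm{V-W[v]}_\infty\to0$, and $\norm{u-v}_2\to0$ by \eqref{eq:decomp}. Bounded convergence therefore gives \eqref{eq:scattering} with the norm restricted to $|x|\le Lt$, for every $L$. By Lemma~\ref{lem:global}, $\norm u_{L^2(|x|\ge Lt)}\lesssim1/L$. Letting $L\to\infty$, we obtain $\alpha\in L^2$ and \eqref{eq:scattering}. Theorem~\ref{thm:main} is proved.

\subsection{Necessity of the condition $q>2$}
Suppose that a solution as in Proposition~\ref{prop:sharp} exists. By Galilean invariance we may take $k=0$. For $T\to\infty$ and $1\le t\le2$, set
\[
 U_T(t,r)=A(T)^{-1}e^{-i\gamma(T)}u\bigl(Tt,X(T)+r/A(T)\bigr).
\]
These functions are uniformly bounded and solve
\[
 \partial_tU_T=iTA(T)^2\bigl(\partial_r^2U_T+2|U_T|^2U_T\bigr)-\varepsilon TA(T)^q|U_T|^qU_T.
\]
Since $q\le2$, the first coefficient has a finite limit. The second tends to $\varepsilon c^q$. So the $U_T$ are equicontinuous in $t$ as distributions in $r$. They also lie within $o(1)$ of functions that are uniformly Lipschitz in $r$. A subsequence therefore converges locally uniformly to a solution $U$ of the limiting equation, with $U(1,r)=\sech r$.

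For $t$ near $1$ the limit is nonzero, and so it has the form
\[
 U(t,r)=e^{i\theta(t)}t^{-1/q}\sech\bigl(t^{-1/q}(r-r_0(t))\bigr)
\]
with continuous parameters. Its phase does not depend on $r$. The limiting equation then gives $\partial_t|U|=-\varepsilon c^q|U|^{q+1}$, that is,
\[
 |U(t,r)|^{-q}=\cosh^qr+q\varepsilon c^q(t-1).
\]
For $t>1$, these two formulas give different exponential rates as $r\to\infty$. This contradiction proves Proposition~\ref{prop:sharp}.

\end{document}
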